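\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm, right=3cm, top=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Nat}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aut}{\textup{Aut}}

\title{Baire measurable matchings in vertex-transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which infinite, locally finite, vertex-transitive graphs always admit Baire measurable perfect matchings: the only obstruction is an automorphism with a finite, odd number of orbits. In particular, every Schreier graph of a free Borel action of a one-ended group has such a matching. For one-ended groups this was known in the non-amenable case and in the bipartite case. The same criterion governs computable perfect matchings. We also characterize the Cayley graphs that have a factor-of-i.i.d.\ perfect matching, which completes the answer to a question of Lyons and Nazarov.
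\end{abstract}

\maketitle

\section{Introduction}

This paper is about perfect matchings in Borel graphs with vertex-transitive components. Kastner and Lyons \cite{KL} found Baire measurable perfect matchings in all such graphs whose components are locally finite and non-amenable. We replace non-amenability by a condition that is both necessary and sufficient. Call an infinite, connected, locally finite graph \textbf{oddly periodic} if one of its automorphisms has a finite, odd number of orbits on the vertices. Such a graph is quasi-isometric to $\Z$, so it has two ends. Our main theorem says that these graphs are the only exceptions.

\begin{theorem}\label{main}
Let $G$ be a Borel graph whose components are infinite, locally finite, vertex-transitive, and not oddly periodic. Then $G$ has a Borel perfect matching on a Borel comeager invariant set. Conversely, for every oddly periodic graph $H$ there is a Borel graph with all components isomorphic to $H$ that has no such matching.
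\end{theorem}

\begin{corollary}\label{maincor}
Let $\Gamma$ be an infinite group with a fixed finite symmetric generating set. The Schreier graphs of all free Borel actions of $\Gamma$ have Baire measurable perfect matchings if and only if $\Gamma$ has no cyclic subgroup of finite odd index.
\end{corollary}

The excluded groups are exactly the semidirect products $\Delta\rtimes\Z$ with $\Delta$ finite of odd order.

Besides \cite{KL}, which builds on the bipartite theorem of Marks and Unger \cite{MU}, the closest earlier result is that of Bowen, Poulin, and Zomback \cite{BPZ}. They obtained Baire measurable perfect matchings in one-ended regular \emph{bipartite} Borel graphs. Bowen, Conley, and Weilacher \cite{BCW} treated regular bipartite graphs of odd degree, and Weilacher \cite{We} treated abelian groups. Two-ended bipartite Cayley graphs were handled by Bowen, Kun, and Sabok \cite{BKS}; see also Murray \cite{Mu}. The main new case of Theorem~\ref{main} is therefore that of amenable non-bipartite graphs. For one-ended graphs our proof uses a condition on edge cuts in place of transitivity (Theorem~\ref{strictthm}), and for two-ended graphs it gives a Borel matching everywhere (Theorem~\ref{twothm}).

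The computable theorem of \cite{KL} extends in the same way.

\begin{theorem}\label{maincomp}
Let $H$ be an infinite, connected, locally finite, vertex-transitive graph. Every highly computable graph with all components isomorphic to $H$ has a computable perfect matching if and only if $H$ is not oddly periodic.
\end{theorem}

Our last result concerns measure. Lyons and Nazarov \cite{LN} asked which Cayley graphs have a factor-of-i.i.d.\ perfect matching; see also \cite[Question~13.5]{KM}. Cs\'oka and Lippner \cite{CL} settled the non-amenable case. Bowen, Kun, and Sabok \cite{BKS} settled the bipartite case and asked whether every one-ended Cayley graph has such a matching. We supply the remaining cases.

\begin{theorem}\label{mainfiid}
A Cayley graph of an infinite finitely generated group $\Gamma$ has a factor-of-i.i.d.\ perfect matching if and only if $\Gamma$ has no cyclic subgroup of finite odd index.
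\end{theorem}

Several ideas are borrowed. The scheme of matching one sparse set at a time comes from \cite{MU}, and its combination with Tutte's theorem from \cite{KL}. Our collars play a role like that of the connected toasts in \cite{BKS,BPZ}. Integer edge weights of both signs are familiar from Lov\'asz's matching lattice \cite{Lo}, and the rounding of fractional matchings is central to \cite{BKS}. What replaces expansion in our argument is the following observation. A failure of Tutte's condition caused by few prescribed edges has few ``defects'', and yet every collar separating the prescribed edges must contain a defect.

\section{Notation}

All graphs are simple and locally finite. For a set $F$ of vertices, $E[F]$ is the set of edges with both endpoints in $F$, and $\partial F$ is the set of edges with exactly one endpoint in $F$. We abbreviate $\partial\{v\}$ to $\partial v$. The closed ball of radius $r$ about $v$ is $B_r(v)$. If $z$ is a function on edges, then $z(D)=\sum_{e\in D}z(e)$. An \textbf{odd component} is a finite component of odd size.

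The set of vertices covered by a matching $M$ is $V(M)$. We call $M$ \textbf{extendable} if it is contained in a perfect matching. By compactness, this holds if and only if all finite subsets of $M$ are extendable. An \textbf{obstruction} is an inclusion-minimal non-extendable matching. In a graph with a perfect matching, every obstruction is finite, is nonempty, and lies in one component.

An infinite connected graph of bounded degree is \textbf{non-amenable} if for some $m\in\Nat$ we have $|F|\le m|\partial F|$ for all finite $F$. An infinite connected vertex-transitive graph has one, two, or infinitely many ends, and in the last case it is non-amenable \cite{SW}.

The vertex set of a \textbf{Borel graph} may be any Borel subset of a Polish space. A \textbf{Baire measurable perfect matching} is a Borel perfect matching on an invariant Borel set whose complement in $V(G)$ is meager in that space. With this convention, we may split $G$ into countably many invariant Borel pieces and treat them separately.

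We use the Lusin--Novikov and Feldman--Moore theorems freely. For each $r$, the vertex set is a countable union of Borel sets whose distinct points are at distance greater than $r$, and there is a maximal such set that is Borel \cite{KST}. By compactness, the edges that can be added to a given extendable Borel matching while keeping it extendable form a Borel set. Consequently, if $G$ has a perfect matching and some Borel set meets each component in a finite nonempty set, then $G$ has a Borel perfect matching. Indeed, we can enumerate each component in a Borel way and match greedily.

The \textbf{Cayley graph} of $\Gamma$ joins $\gamma$ to $s\gamma$, and the \textbf{Schreier graph} of a free action joins $x$ to $s\cdot x$, for each non-identity generator $s$. A \textbf{factor-of-i.i.d.\ perfect matching} is a Borel perfect matching on an invariant conull subset of the Schreier graph of the Bernoulli shift $[0,1]^\Gamma$.

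\section{Perfect matchings}

We start from the locally finite form of Tutte's theorem \cite{Tu}.

\begin{theorem}[Tutte]
A locally finite graph $G$ has a perfect matching exactly when there is no finite set $X$ such that $G-X$ has more than $|X|$ odd components.
\end{theorem}

The proof of Theorem~\ref{main} has two parts. This section deals with graphs that are one-ended or non-amenable, and the next with two-ended graphs. Both parts use the following condition.

\begin{definition}
A $d$-regular graph, $d\ge2$, is \textbf{strict} if $|\partial F|>d$ for every finite set $F$ of odd size at least $3$.
\end{definition}

\begin{theorem}\label{strictthm}
Let $G$ be a strict $d$-regular Borel graph in which every component is one-ended or non-amenable. Then $G$ has a Baire measurable perfect matching.
\end{theorem}

Vertex-transitive graphs are strict apart from trivial cases. This is essentially contained in \cite[Section~2]{CL}.

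\begin{lemma}\label{structure}
Let $H$ be infinite, connected, $d$-regular, and vertex-transitive. Then $H$ is the bi-infinite path, or $H$ is strict, or the edges of $H$ lying in no triangle form a perfect matching.
\end{lemma}

\begin{proof}
By \cite[Lemma~2.3]{CL}, every finite nonempty set has at least $d$ boundary edges. Suppose that $d\ge3$ and $H$ is not strict. Take a smallest finite $F$ with $|F|\ge2$ and $|\partial F|=d$. Since $2d-2>d$, we have $|F|\ge3$.

Suppose an automorphic image $F'\ne F$ meets $F$. Both $|\partial(F\cap F')|+|\partial(F\cup F')|$ and $|\partial(F\setminus F')|+|\partial(F'\setminus F)|$ are at most $|\partial F|+|\partial F'|=2d$. So $F\cap F'$ and $F\setminus F'$ have exactly $d$ boundary edges each. By minimality they are singletons, which contradicts $|F|\ge3$.

Hence the images of $F$ partition $V(H)$, and $F$ induces a $k$-regular graph for some $k<d$. Now
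\[ d=|F|(d-k)\ge(k+1)(d-k)=d+k(d-k-1). \]
As $|F|>1$, this forces $k=d-1$ and $|F|=d$. So $H$ is partitioned into cliques of size $d$, and one edge at each vertex leaves its clique. These are exactly the edges in no triangle.
\end{proof}

\begin{definition}
Let $M$ be a finite matching. A \textbf{barrier} for $M$ is a finite set $X$ disjoint from $V(M)$ such that, with $Y=X\cup V(M)$, the graph $G-Y$ has more than $|X|$ odd components. Its \textbf{defect set} $D$ consists of the edges that meet $V(M)$, together with the edges that meet $X$ and do not meet an isolated vertex of $G-Y$.
\end{definition}

By Tutte's theorem, $M$ has a barrier if and only if it is not extendable.

\begin{lemma}\label{count}
Let $G$ be strict and $d$-regular, and put $c=2d(d+2)$.
\begin{enumerate}
\item The defect set of any barrier for $M$ satisfies $|D|<c|M|$. In particular, $G$ has a perfect matching.
\item If $M$ is an obstruction, then there is a finite connected set $F\supseteq V(M)$ with $|\partial F|<c|M|$ such that no matching containing $M$ covers $F$.
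\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $G-Y$ has $s$ isolated vertices and $b$ other odd components, so that $|X|<s+b$. Let $D_0$ be the set of edges that meet $Y$ and none of these isolated vertices. At most $d|Y|$ edges meet $Y$, and strictness gives $(d+1)b\le|D_0|$. Therefore
\[ |D_0|\le d(|Y|-s)<d(2|M|+b)\le 2d|M|+\frac{d}{d+1}|D_0|. \]
Thus $|D_0|<2d(d+1)|M|$, and $|D|\le|D_0|+2d|M|<c|M|$. It follows that the empty matching has no barrier.

For (2), consider the subgraph induced on the union of $Y$ and the odd components of $G-Y$. One of its components $F$ contains more of these odd components than points of $X$. Then $\partial F\subseteq D$. A matching that contains $M\cap E[F]$ and covers $F$ would match each of these odd components to a point of $X\cap F$, which is impossible. By minimality, $M\subseteq E[F]$.
\end{proof}

Next we locate the defects. Let $H$ be a connected graph. If $H$ is bipartite, let $\sigma:V(H)\to\{1,-1\}\subseteq\Z$ be a proper coloring. Otherwise let $\sigma$ be the constant $1\in\Z/2\Z$. In both cases $\sigma(u)=-\sigma(v)$ on every edge $uv$. For a vertex set $L$ with $\partial L$ finite, the \textbf{flux} of a perfect matching $N$ is
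\[ \phi_L(N)=\sum_{uv\in N,\ u\in L,\ v\notin L}\sigma(u), \]
an element of $\Z$ or of $\Z/2\Z$. Adding a vertex $w$ to $L$ adds $\sigma(w)$ to the flux, and complementing $L$ negates it. In particular, when $L$ is finite, all perfect matchings have the same flux.

\begin{definition}
A \textbf{collar} in $H$ is a pair $(L,Z)$, where $L\subseteq V(H)$ and $Z$ is a finite connected subgraph that contains every edge of $\partial L$. If $H$ is not bipartite, we also require $Z$ to contain an odd cycle.
\end{definition}

\begin{lemma}\label{patch}
Let $M$ be a finite matching in $H$, and let $(L,Z)$ be a collar. Suppose there are perfect matchings $N_1\supseteq M\cap E[L]$ and $N_2\supseteq M\setminus E[L]$ with $\phi_L(N_1)=\phi_L(N_2)$. Then the defect set $D$ of any barrier $X$ for $M$ contains an edge of $Z$.
\end{lemma}

\begin{proof}
Suppose not. Let $z_0$ be the indicator function of $N_1$ on the edges that meet $L$, and of $N_2$ on all other edges. Since $M\subseteq D$, no edge of $M$ lies in $\partial L$, so $z_0=1$ on $M$. Put $b(v)=1-z_0(\partial v)$. This vanishes on $L$, and for $v\notin L$ it equals $|N_2\cap\partial L\cap\partial v|-|N_1\cap\partial L\cap\partial v|$. Hence $b$ is supported on $V(Z)$, and
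\[ \sum_v\sigma(v)b(v)=\phi_L(N_1)-\phi_L(N_2)=0. \]

We claim that some integer-valued $y$ supported on $E(Z)$ has $y(\partial v)=b(v)$ for all $v$. Fix a root in $Z$, on an odd cycle of $Z$ if there is one. Working inward from the leaves of a spanning tree, we can satisfy the equation at every vertex but the root. Each edge contributes zero to $\sum_v\sigma(v)y(\partial v)$. So the error $\eta$ at the root is zero if $H$ is bipartite, and is even otherwise. In the second case we remove it by adding $\eta/2$ and $-\eta/2$ alternately around the odd cycle. This proves the claim.

Let $z=z_0+y$. Then $z(\partial v)=1$ for all $v$, and $z=z_0\ge0$ on $D$. Since $z=1$ on $M$, it vanishes on all other edges that meet $V(M)$. Let $C$ be an odd component of $H-(X\cup V(M))$. The integer $z(\partial C)=|C|-2z(E[C])$ is odd. It equals $1$ if $C$ is a single vertex, and otherwise it is nonnegative because $\partial C\subseteq D$. So $z(\partial C)\ge1$, and only edges from $C$ to $X$ contribute to it. Every edge that meets $X$ and no odd component lies in $D$. Therefore
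\[ |X|=\sum_{v\in X}z(\partial v)\ge\sum_C z(\partial C)>|X|, \]
a contradiction.
\end{proof}

We need a version of \cite[Lemma~3.1]{MU} in which the required separation may depend on the point. The proof is the same.

\begin{lemma}\label{sparse}
Let $G$ be a Borel graph, and let $\rho_n:V(G)\to\Nat$, $n\in\Nat$, be Borel. There are integers $1\le r_0\le r_1\le\cdots$ and Borel sets $A_n$ such that $\rho_n\le r_n$ on $A_n$, distinct points of $A_n$ are at distance greater than $2r_n$, and $\bigcup_nA_n$ contains an invariant Borel set with meager complement in $V(G)$.
\end{lemma}

\begin{proof}
After adding isolated vertices, we may assume that $V(G)$ is Polish. Fix a countable group of Borel automorphisms of this space whose orbits are the components. List all pairs $(T_n,U_n)$ consisting of a group element and a nonempty basic open set.

Choose $r_n$, at least $1$ and at least all earlier terms, so that $T_n^{-1}\{\rho_n\le r_n\}$ is nonmeager in $U_n$. Split $\{\rho_n\le r_n\}$ into countably many Borel sets with the required separation. Let $A_n$ be one whose preimage under $T_n$ is nonmeager in $U_n$. Then $T^{-1}(\bigcup_nA_n)$ is comeager for every group element $T$. The intersection of these sets is as required.
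\end{proof}

\begin{lemma}\label{criterion}
Let $G$ be a Borel graph with a perfect matching, let $c\ge1$ be an integer, and let $\rho:V(G)\times\Nat\to\Nat$ be Borel. Suppose that for each obstruction $M$ there is an edge set $D$ with $|D|\le c|M|$ such that, for all $v\in V(M)$ and $k\in\Nat$, the ball $B_{\rho(v,k)}(v)$ contains either all of $V(M)$ or at least $k$ edges of $D$. Then $G$ has a Baire measurable perfect matching.
\end{lemma}

\begin{proof}
Put $k_n=2^{n+2}c$, and apply Lemma~\ref{sparse} to $\rho_n(v)=\rho(v,k_n)$. We construct Borel matchings $M_n$ whose partial unions are extendable matchings. Suppose $M_{<n}=\bigcup_{j<n}M_j$ is extendable. For each $v\in A_n\setminus V(M_{<n})$, let $e_v$ be the least edge at $v$, in a fixed Borel linear order, such that $M_{<n}\cup\{e_v\}$ is an extendable matching. Let $M_n$ be the set of these edges, which are pairwise disjoint.

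Suppose $M_{<n}\cup M_n$ contains an obstruction $M$, and take $D$ as in the hypothesis. By the choice of the edges $e_v$, at least two edges of $M$ belong to $M_n$. So $V(M)$ lies in no ball of radius $r_n$. Fix $j\le n$. For each $e_v\in M\cap M_j$, the ball $B_{r_j}(v)$ then contains $k_j$ edges of $D$, and these balls are disjoint. Hence
\[ |M|=\sum_{j\le n}|M\cap M_j|\le\sum_{j\le n}\frac{|D|}{k_j}\le\frac{|M|}{2}, \]
which is absurd. So the construction continues, and $\bigcup_nM_n$ is a Borel matching that covers $\bigcup_nA_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{strictthm}]
By Lemma~\ref{count}, $G$ has a perfect matching. After splitting $G$ into countably many invariant Borel pieces, we are in one of three cases.

\emph{Case 1: for a fixed $m$, every finite set satisfies $|F|\le m|\partial F|$.} We argue as in \cite{KL}. Given an obstruction $M$, take $F$ from Lemma~\ref{count}(2). Then $|E[F]|\le d|F|\le dmc|M|$. If $v\in V(M)$ and $V(M)\not\subseteq B_k(v)$, then $B_k(v)$ contains $k$ edges of $E[F]$, because $F$ is connected. So Lemma~\ref{criterion} applies with the edge set $E[F]$, the constant $dmc$, and $\rho(v,k)=k$.

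\emph{Case 2: every component is non-bipartite, but becomes bipartite when some finite set is removed.} Each component then has a finite, nonzero number of shortest odd cycles. Their union is a Borel set meeting each component in a finite nonempty set. So $G$ has a Borel perfect matching.

\emph{Case 3: every component is one-ended, and none is as in Case 2.} Let $K$ be a finite nonempty subset of a component $H$. Let $O$ be the infinite component of $H-K$, and let $L$ be the finite set $V(H)\setminus O$. If $H$ is not bipartite, then $O$ contains an odd cycle. Adding a large finite connected subgraph of $O$ to the edges of $\partial L$, we get a collar $(L,Z)$ such that $K\subseteq L$ and $Z$ has no edge in $E[K]$.

Start with $K=B_1(v)$ and repeat, each time enlarging $K$ to contain $L\cup V(Z)$. This shows that some ball about $v$ contains $k$ collars $(L_i,Z_i)$ with $B_1(v)\subseteq L_i$ and with the $Z_i$ pairwise edge-disjoint. Let $\rho(v,k)$ be the least radius of such a ball. This is a Borel function.

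Let $M$ be an obstruction, and let $D$ be the defect set of a barrier for $M$ in its component. Then $|D|<c|M|$. Suppose that $v\in V(M)$ and $V(M)\not\subseteq B_{\rho(v,k)}(v)$. For each $i$, both $M\cap E[L_i]$ and $M\setminus E[L_i]$ are proper subsets of $M$, so both extend to perfect matchings. These have the same flux across $L_i$, since $L_i$ is finite. By Lemma~\ref{patch}, each $Z_i$ contains an edge of $D$. So Lemma~\ref{criterion} applies.
\end{proof}

\section{Two-ended graphs}

To treat graphs and group actions together, fix a connected two-ended graph $H$, a vertex $o$, and a transitive group $A\le\Aut(H)$. A Borel graph $G$ is \textbf{modeled on} $(H,A)$ if there are isomorphisms $\iota_v$ from $H$ onto the component of $v$, Borel in $v$, such that $\iota_v(o)=v$ and $\iota_u^{-1}\iota_v\in A$ whenever $u$ and $v$ lie in the same component.

Any Borel graph with components isomorphic to $H$ is modeled on $(H,\Aut(H))$. To see this, choose the lexicographically least isomorphism taking $o$ to $v$, which exists by compactness. The Schreier graph of a free action of a two-ended group $\Gamma$ is modeled on the Cayley graph, with $\Gamma$ acting by right translations and $\iota_v(\gamma)=\gamma\cdot v$.

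\begin{theorem}\label{twothm}
If no element of $A$ has a finite, odd number of orbits, then every Borel graph modeled on $(H,A)$ has a Borel perfect matching.
\end{theorem}

A \textbf{half} of $H$ is an infinite, co-infinite vertex set with finite boundary. Up to finite sets there are just two halves, and they are complementary. So whether two perfect matchings have the same flux does not depend on the half used to measure it. Fix a half $L$. The elements $g\in A$ with $gL\,\triangle\,L$ finite form a subgroup $A^+$ of index at most $2$. On it we define
\[ \tau(g)=|gL\setminus L|-|L\setminus gL|. \]
This is unchanged by finite modifications of $L$, and it changes sign when $L$ is complemented. Hence $\tau:A^+\to\Z$ is a homomorphism, and $\tau(aga^{-1})=-\tau(g)$ for $a\in A\setminus A^+$. The next lemma is standard.

\begin{lemma}\label{tau}
If $\tau(g)\ne0$, then $g$ has exactly $|\tau(g)|$ orbits, all infinite. The kernel of $\tau$ has finite orbits, so $\tau$ is not identically zero.
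\end{lemma}

\begin{proof}
We have $\tau(g)=\sum_v\big(1_L(g^{-1}v)-1_L(v)\big)$. If one orbit of $g$ is finite, then all are, by local finiteness, and the sum is zero. Otherwise the orbit of $v$ contributes
\[ \lim_{n\to-\infty}1_L(g^nv)-\lim_{n\to\infty}1_L(g^nv)\in\{0,1,-1\}. \]
Adjacent vertices give the same value because $\partial L$ is finite. This proves the first statement.

Let $K$ be a finite connected set that contains a given vertex $v$ and the endpoints of $\partial L$. Suppose $g\in A^+$ and $gK\cap K=\emptyset$. Then $gK$ lies on one side of $\partial L$, and $K$ lies on one side of $\partial(gL)$. The intersection of the two opposite sides avoids $K\cup gK$. It therefore has no boundary edges, and so it is empty. Both $L\cap gL$ and the complement of $L\cup gL$ are infinite, so one of $L$ and $gL$ contains the other. Their boundaries differ, so $\tau(g)\ne0$. Thus elements of $\ker\tau$ move $v$ a bounded distance.
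\end{proof}

\begin{proof}[Proof of Theorem~\ref{twothm}]
By Lemma~\ref{tau}, $\tau$ takes only even values and vanishes on vertex stabilizers.

Suppose first that $A^+$ is not transitive. Then it has two orbits, which are exchanged by $A\setminus A^+$. Choose an edge $uv$ joining them, and $a\in A$ with $au=v$. Define $h(gu)=h(gv)=\tau(g)$ for $g\in A^+$. The level sets of $h$ are finite. Conjugation by $a$ fixes $a^2$, so $\tau(a^2)=0$. The $A$-orbit of the edge $uv$ consists of the edges $g\{u,v\}$ and $g\{v,a^2u\}$ for $g\in A^+$, and each of these lies within a level set. This orbit is therefore an $A$-invariant regular bipartite spanning subgraph with finite components. The maps $\iota_v$ carry it to a Borel subgraph of $G$, which has a Borel perfect matching.

Now suppose that $A^+$ is transitive, and define the height $h(go)=\tau(g)$. Its range is $m\Z$ for some even $m>0$. Its level sets are finite, and it changes by a bounded amount along edges. So the sets $L_t=\{h\le t\}$, for $t\in m\Z$, are halves. An element with $\tau(g)=m$ maps $L_t$ to $L_{t+m}$, so every level set has exactly $m$ vertices. For $a\notin A^+$ we have $h(av)=h(ao)-h(v)$. Thus $A$ permutes the cuts $\partial L_t$. Since $m$ is even, $H$ is not the bi-infinite path. By Lemma~\ref{structure}, we may assume that $H$ is strict, of degree $d$.

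\emph{Step 1: there is a perfect matching $N$ all of whose images under $A$ have the same flux.} If $H$ is not bipartite, any $N$ works, because the parity of $|N\cap\partial L_t|$ does not depend on $t$. If $H$ is bipartite, put
\[ \phi^*_L=\frac1d\sum_{uv\in E(H),\ u\in L,\ v\notin L}\sigma(u). \]
When $L$ is modified finitely or complemented, or $\sigma$ is negated, this changes exactly as $\phi_L(N)$ does. So the condition $\phi_L(N)=\phi^*_L$ on $N$ is $A$-invariant, and it suffices to satisfy it.

Some $g\in A^+$ exchanges the two color classes. Then $-2\phi_L^*=\phi^*_{gL}-\phi^*_L$ is an integer with the parity of $\tau(g)$. Hence $\phi^*_L\in\Z$. By K\H{o}nig's theorem and compactness, $E(H)$ splits into $d$ perfect matchings, and their fluxes average to $\phi^*_L$. Choose two of them with $\phi_L(N')\le\phi^*_L\le\phi_L(N'')$.

The components of $N'\triangle N''$ are alternating cycles and bi-infinite paths, and only finitely many meet $\partial L$. Switching along one of them changes the flux by the net number of times that it leaves $L$, when suitably oriented. This number is $0$ or $\pm1$. Switching them one at a time, we reach flux $\phi^*_L$.

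\emph{Step 2: distant copies of a piece of $N$ are compatible.} Let $P$ be the finite set of edges of $N$ that meet an endpoint of $\partial L_0$. We claim that $aP\cup a'P$ is an extendable matching whenever $a,a'\in A$ and the distance from $ao$ to $a'o$ exceeds some constant $r$.

Fix a collar $(L_0,Z)$. Translating it by $A^+$ gives collars $(L_t,Z_t)$ in which the heights of $Z_t$ are within a fixed distance of $t$. If $r$ is large, then $h(ao)$ and $h(a'o)$ are far apart. So there are $2c|P|$ edge-disjoint such collars with $V(aP)$ on one side of the cut and $V(a'P)$ on the other. By Lemma~\ref{patch}, applied to $aN$ and $a'N$, the defect set of a barrier for $aP\cup a'P$ would meet all of them. This contradicts Lemma~\ref{count}, and the claim follows.

\emph{Step 3: the matching.} Let $S\subseteq V(G)$ be a maximal Borel set with pairwise distances greater than $r$, and put $M=\bigcup_{v\in S}\iota_v(P)$. Identify a component of $G$ with $H$ by one of the maps $\iota_u$. The heights of the points of $S$ are unbounded in both directions, and they are far apart if $r$ is large. Each $\iota_v(P)$ covers all endpoints of one of the cuts $\partial L_t$, with $|t-h(v)|\le m$.

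So every component of $G-V(M)$ is finite and lies between the cuts of two consecutive points $v,v'\in S$. For large $r$, it is also a component of $G-V(\iota_v(P)\cup\iota_{v'}(P))$. By Step~2 it has a perfect matching. Hence $M$ extends to a Borel perfect matching.
\end{proof}

The negative results use the familiar parity argument for irrational rotations; compare \cite{BKS}.

\begin{lemma}\label{parity}
Let $g$ be an automorphism of an infinite connected graph $H$ with a finite, odd number of orbits. Let $T$ be a homeomorphism of a nonempty Polish space such that $T^2$ is topologically transitive. Then no Borel map $x\mapsto N_x$ from a $T$-invariant comeager set to the perfect matchings of $H$ satisfies $N_{Tx}=gN_x$. The same holds on conull sets if $T$ preserves a probability measure for which $T^2$ is ergodic.
\end{lemma}

\begin{proof}
All orbits of $g$ are infinite. Let $v_1,\dots,v_m$ represent them, and put $L=\{g^nv_i:n\le0,\ i\le m\}$. Then $\partial L$ is finite, and $gL$ is $L$ together with $m$ more vertices. So $p(N)=|N\cap\partial L|\bmod2$ satisfies
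\begin{equation}\label{flip}
p(gN)=p(N)+1.
\end{equation}
The set $\{x:p(N_x)=0\}$ is $T^2$-invariant, so it is meager or comeager (respectively, null or conull). But $T$ maps it onto its complement in the domain.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $G$ is $d$-regular. The bi-infinite path is oddly periodic, and the edges lying in no triangle form a Borel set. So by Lemma~\ref{structure} we may assume that $G$ is strict. Theorem~\ref{strictthm} handles the components that are not two-ended.

By Lemma~\ref{tau}, a two-ended vertex-transitive graph has a free action of $\Z$ with finitely many orbits, so it is determined by finite data. There are thus only countably many isomorphism types. Each type defines an invariant Borel set, to which we apply Theorem~\ref{twothm}.

For the converse, take $g$ and $v_1,\dots,v_m$ as in Lemma~\ref{parity}, and let $T$ be an irrational rotation of the circle $\mathbb{T}$. For $x\in\mathbb{T}$, define $j_x(g^nv_i)=(T^{-n}x,i)$. Then $j_{Tx}\circ g=j_x$. The images of $E(H)$ under the maps $j_x$ form a Borel graph on $\mathbb{T}\times\{1,\dots,m\}$, and each $j_x$ is an isomorphism onto a component. A Baire measurable perfect matching $M$ would give a map $N_x=j_x^{-1}(M)$ contradicting Lemma~\ref{parity}.
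\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincor}]
Right translation by $g$ has $[\Gamma:\langle g\rangle]$ orbits. So the positive direction follows from Theorem~\ref{twothm} if $\Gamma$ is two-ended, and from Theorem~\ref{main} otherwise.

Suppose $\langle g\rangle$ has finite odd index. Let $T$ be the action of $g$ on the free part of $[0,1]^\Gamma$. Then $T^2$ is topologically transitive, and it is ergodic for the product measure. A matching $M$ of the Schreier graph pulls back along $\gamma\mapsto\gamma\cdot x$ to a matching $N_x$ of the Cayley graph, with $N_{Tx}=N_xg^{-1}$. By Lemma~\ref{parity}, a Borel $M$ cannot be perfect on an invariant comeager set, nor on an invariant conull set.
\end{proof}

\section{Computable matchings}

A graph on $\Nat$ is \textbf{highly computable} if its edge relation and its degree function are computable. We first bound the size of sets with small boundary.

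\begin{lemma}\label{iso}
Let $H$ be infinite, connected, vertex-transitive, and not two-ended. There is a nondecreasing function $n$ such that $|F|\le n(k)$ for every finite $F$ with $|\partial F|\le k$. If $H$ is a component of a highly computable graph, then $n$ can be taken computable.
\end{lemma}

\begin{proof}
If $H$ is non-amenable, a linear function works. Otherwise $H$ is one-ended. By transitivity it is not as in Case~2 of the proof of Theorem~\ref{strictthm}. So the radii $\rho(v,k)$ of Case~3 exist. They do not depend on $v$, and they can be found by search. Put $n(0)=0$ and $n(k)=n(k-1)+|B_{\rho(v,k+1)}(v)|$.

We use induction on $k$. Let $0<|\partial F|\le k$, and let $v$ be an endpoint of an edge of $\partial F$. Among the $k+1$ collars about $v$ there is one, $(L,Z)$, with no edge in $\partial F$. Then $V(Z)$ is contained in $F$ or is disjoint from it. Put $F'=F\cup L$ in the first case and $F'=F\setminus L$ in the second. In both cases $\partial F'\subseteq\partial F\setminus E[L]$, which has at most $k-1$ edges. So $|F|\le|F'|+|L|\le n(k)$.
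\end{proof}

\begin{proof}[Proof of Theorem~\ref{maincomp}]
Suppose first that $H$ is not two-ended. By Lemma~\ref{structure}, we may assume that it is strict. Lemmas~\ref{count}(2) and~\ref{iso} show that a finite matching $M$ is extendable if and only if it extends to a matching that covers all vertices within distance $n(c|M|)$ of $V(M)$. So extendability is decidable, and we can match the vertices greedily in order.

Suppose next that $H$ is two-ended and not oddly periodic. We follow the proof of Theorem~\ref{twothm} with $A=\Aut(H)$. That proof uses only the restriction of $\iota_v$ to a fixed ball $B_s(o)$, and any isomorphism taking $o$ to $v$ will do. By compactness there is an $s'$ such that every rooted isomorphism $B_{s'}(o)\to B_{s'}(v)$ agrees on $B_s(o)$ with an isomorphism of components. So suitable restrictions are computable. The set $S$ can be chosen greedily, and finite components can be found and matched by search.

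Finally, suppose that $H$ is oddly periodic. We use a standard diagonalization in the style of \cite{MR}. In the notation of Lemma~\ref{parity}, call $\{g^nv_1,\dots,g^nv_m\}$ the $n$th column. Choose $w$ so that every edge joins columns whose indices differ by at most $w$. For each program, start building two copies of $H$. At each stage add one column at each end of both copies, together with all edges to the vertices already present.

Suppose the program eventually decides all edges of $\partial L$ in both copies. Then we join the two finite pieces end to end, inserting either $w$ or $w+1$ new columns, and continue with a single copy. No edges between old vertices are needed. By \eqref{flip}, for one of the two choices the program's answers agree with no perfect matching, and we make that choice. The resulting graph is highly computable, its components are isomorphic to $H$, and no program computes a perfect matching of it.
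\end{proof}

\section{Factor-of-i.i.d.\ matchings}

Let $\mu$ be a Borel probability measure on $V(G)$, not necessarily invariant. We say that $G$ is \textbf{$\mu$-hyperfinite} if, on an invariant conull Borel set, its connectedness relation is an increasing union of Borel equivalence relations with finite classes.

\begin{theorem}\label{measure}
Let $H$ be infinite, connected, vertex-transitive, non-bipartite, and not oddly periodic. Let $G$ be a $\mu$-hyperfinite Borel graph with all components isomorphic to $H$. Then $G$ has a Borel perfect matching on an invariant conull Borel set.
\end{theorem}

By Theorem~\ref{twothm} and Lemma~\ref{structure}, we may assume that $H$ is strict, of degree $d$, and not two-ended. We will use the following description of the matching polytope \cite{Ed}.

\begin{theorem}[Edmonds]
A nonnegative function $x$ on the edges of a finite graph is a convex combination of indicator functions of matchings if and only if $x(\partial v)\le1$ for all $v$ and $x(E[F])\le(|F|-1)/2$ for all $F$ of odd size.
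\end{theorem}

The key step turns any matching into a fractional perfect matching that satisfies Edmonds's inequalities, with little change far from the uncovered vertices.

\begin{lemma}\label{interp}
For each $t\in(0,1)$ there is an $R\in\Nat$ with the following property. Let $M$ be a Borel matching in $G$, and let $U=V(G)\setminus V(M)$. Then there is a Borel function $x:E(G)\to[0,1]$ such that
\begin{enumerate}
\item $x(\partial v)=1$ for every vertex $v$;
\item $x(\partial F)\ge1$ for every finite $F$ of odd size;
\item $x(e)\ge1-2t$ for every $e\in M$ at distance at least $R$ from $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose in a Borel way a shortest odd cycle $C_v$ through each vertex $v$. These cycles all have the same length, so each edge lies on at most $\kappa$ of them, where $\kappa$ depends only on $H$. Put $k=\lceil2d/t\rceil$, and take $n=n(k)$ from Lemma~\ref{iso}. Choose $R$ so that $k(n+\kappa)/R\le t/d$. In particular, $\kappa/R\le t/(2d)$.

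Let $\delta(e)$ be the least distance from an endpoint of $e$ to $U$, and define
\[ \psi(e)=\max\Big\{t,\,1-\frac{\delta(e)}{R}\Big\},\qquad x_0(e)=(1-\psi(e))1_M(e)+\frac{\psi(e)}{d}. \]
Put $b(v)=1-x_0(\partial v)$. If $v\in U$, then $\psi=1$ on $\partial v$, so $b(v)=0$. If $v$ is covered by $e\in M$, then $b(v)$ is $\psi(e)$ minus the average of $\psi$ over $\partial v$. So $|b(v)|\le1/R$ in all cases.

For each $v$, add $b(v)/2$ and $-b(v)/2$ alternately around $C_v$, with $b(v)/2$ on both edges at $v$. This corrects the sum at $v$ and changes no other vertex sum. The resulting function $x$ satisfies (1), and $|x-x_0|\le\kappa/R$. Hence $x\ge t/(2d)$ everywhere, and (3) holds.

For (2), we may pass to an odd component of the subgraph induced on $F$. So assume that $F$ is connected and $|F|\ge3$. If $|\partial F|\ge k$, then $x(\partial F)\ge kt/(2d)\ge1$. Otherwise $|F|\le n$, so $\psi$ varies by at most $n/R$ on the edges that meet $F$.

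If $F$ meets $U$, let $e_0$ be an edge at a vertex of $F\cap U$, so that $\psi(e_0)=1$. If not, parity gives an edge $e_0\in M\cap\partial F$. In both cases, strictness yields
\[ x(\partial F)\ge1-\psi(e_0)+\frac{d+1}{d}\,\psi(e_0)-\frac{k(n+\kappa)}{R}\ge1+\frac td-\frac{k(n+\kappa)}{R}\ge1.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{measure}]
Average $\mu$, with positive weights, over a countable group of Borel automorphisms whose orbits are the components. This does not change the invariant conull sets. So we may assume that every null set lies in an invariant null set. After discarding an invariant null set, let $\mathcal{E}_0\subseteq\mathcal{E}_1\subseteq\cdots$ be finite Borel equivalence relations whose union is the connectedness relation.

Put $t_n=2^{-n-1}$, and let $R_n$ be given by Lemma~\ref{interp} for $t_n$. We construct Borel matchings $M_n$, starting from $M_0=\emptyset$. Let $Q_n$ be the set of vertices within distance $R_n$ of a vertex not covered by $M_n$. We will ensure that $\mu(Q_n)\le t_n$ for $n\ge1$.

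Given $M_n$, take $x$ from Lemma~\ref{interp} with $t=t_n$. Choose $j$ so large that
\[ Q=\{v:B_{R_{n+1}+1}(v)\not\subseteq[v]_{\mathcal{E}_j}\} \]
has measure at most $t_{n+1}$. For finite $F$ of odd size, we have $x(E[F])=(|F|-x(\partial F))/2\le(|F|-1)/2$. By Edmonds's theorem, the restriction of $x$ to each $\mathcal{E}_j$-class is a convex combination of matchings of that class. Choose these combinations in a Borel way, for instance by taking the lexicographically least coefficient vector.

For each class, divide $[0,1)$ into consecutive half-open intervals whose lengths are the coefficients. Each $\theta\in[0,1)$ then selects one matching in every class, and so gives a Borel matching $M^\theta$. For uniformly random $\theta$, an edge $e$ inside a class belongs to $M^\theta$ with probability $x(e)$.

If $B_1(v)$ lies in the class of $v$, then $v$ is covered by every matching with a positive coefficient. So for every $\theta$, the choice $M_{n+1}=M^\theta$ gives $Q_{n+1}\subseteq Q$. If $v\notin Q\cup Q_n$, then the edge of $M_n$ at $v$ belongs to $M^\theta$ with probability at least $1-2t_n$. By Fubini's theorem, we can choose $\theta$ so that
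\[ \mu\big(V(G)\setminus V(M_n\cap M_{n+1})\big)\le\mu(Q_n)+t_{n+1}+2t_n. \]
For $n\ge1$ this is at most $4t_n$. By the Borel--Cantelli lemma, almost every vertex is covered by the same edge in $M_n$ for all large $n$. So $\liminf_nM_n$ is a Borel matching that covers almost every vertex. It is therefore perfect on an invariant conull Borel set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainfiid}]
Necessity was shown in the proof of Corollary~\ref{maincor}. For sufficiency, two-ended groups are covered by Theorem~\ref{twothm}. Every Cayley graph of a non-amenable group has a factor-of-i.i.d.\ perfect matching by \cite[Theorem~1.1]{CL}.

In the remaining case $\Gamma$ is amenable and one-ended, and its Bernoulli shift is $\mu$-hyperfinite \cite{OW}. If the Cayley graph is not bipartite, we apply Theorem~\ref{measure}. If it is bipartite, we apply \cite[Corollary~1.2]{BKS}: a regular, one-ended, hyperfinite, bipartite, measure-preserving Borel graph has a measurable perfect matching.
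\end{proof}

\section{Comparison with bipartite matching results}

Theorem~\ref{strictthm} should be set beside the following result from \cite{BPZ}, which does not assume strictness.

\begin{theorem}[Bowen--Poulin--Zomback]
One-ended $d$-regular bipartite Borel graphs have Baire measurable perfect matchings.
\end{theorem}

Our argument also proves this theorem. In a bipartite graph, Hall's theorem gives every finite non-extendable matching a barrier with $s>|X|$, in the notation of Lemma~\ref{count}. Then $|D_0|\le d(|Y|-s)<2d|M|$ with no appeal to strictness, and Case~3 of the proof of Theorem~\ref{strictthm} goes through unchanged. We do not know whether the inequality $|\partial F|>d$ in Theorem~\ref{strictthm} can be weakened to $|\partial F|\ge d$ for non-bipartite graphs. By Lemma~\ref{structure}, this question does not affect the vertex-transitive case.

\end{document}
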